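\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[a4paper,scale={0.72,0.76}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\title[Activated scaling for the random Heisenberg chain]{Activated scaling for the random Heisenberg chain at arbitrarily weak disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

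\begin{abstract}
We study the spin-$\frac12$ antiferromagnetic Heisenberg chain with i.i.d.\ couplings, an interacting model for which disorder is predicted to be \emph{relevant}. For every non-constant law of the couplings, we prove that the spectral gap of $N$ spins is typically at most $\exp(-c\sqrt N)$, and that the magnetization in a small field $B$ is at least $c/\log^2(1/B)$. These one-sided bounds have the exponents predicted by D.~S.~Fisher. The main tool is a new correlation inequality: ground state correlations of quantum ferromagnets are monotone in the local \emph{ratios} of the couplings. It also gives the bound $\nu\le1$ for the quantum Ising model in every dimension, and the divergence of the dynamical exponent of disordered Ising chains of any finite range.
\end{abstract}

\maketitle

\section{Introduction and motivation}

The criterion of Harris \cite{H} predicts when an arbitrarily weak disorder alters a critical point. Its mathematical theory is most developed for pinning models. There, the smoothing inequality of Giacomin and Toninelli \cite{GT} shows that relevant disorder changes the critical exponent. Caravenna, Toninelli and Torri \cite{CTT}, starting from the continuum limit of \cite{CSZ}, showed that it also shifts the critical point in a universal way.

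These proofs use the renewal structure of the model. Continuum limits exist for other systems, but by themselves they only reach the length at which a weak disorder starts to be felt. The question behind this line of work is what a fixed weak disorder does on \emph{all larger scales}, in particular for interacting systems that have no renewal or free fermion structure. We address it for the model on which the strong disorder renormalization group was first developed.

\medskip

Let $X_i,Y_i,Z_i$ be the Pauli matrices acting on the $i$-th factor of $(\mathbb C^2)^{\otimes N}$, with $N$ even. The \emph{random Heisenberg chain} is the Hamiltonian
\begin{equation}\label{eq:H}
H_N:=\sum_{i=1}^{N-1}J_i\,\big(X_iX_{i+1}+Y_iY_{i+1}+Z_iZ_{i+1}\big).
\end{equation}
Our only assumptions on the disorder $((J_i)_{i\in\Z},\bbP)$ are the following.
\begin{itemize}
\item The couplings $J_i$ are i.i.d.\ with values in $(0,\infty)$.
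\item They are not almost surely constant.
\end{itemize}
In imaginary time, \eqref{eq:H} is a planar four-state Potts model in an environment that depends on one coordinate \cite{AN}. Let $\gamma_N$ be its spectral gap, and let $m(B)$ be the ground state magnetization per site of a long chain in a uniform field $B$. The picture in the literature is as follows.
\begin{itemize}
\item For constant couplings, the Bethe ansatz gives a gap of order $1/N$ and a magnetization of order $B$ (see \cite{Gr} for the latter).
\item For random couplings, Fisher \cite{F} analyzed the renormalization scheme of Ma, Dasgupta and Hu \cite{MDH} and predicted \emph{activated scaling}:
\begin{equation}\label{eq:conj}
\log(1/\gamma_N)\asymp\sqrt N,\qquad m(B)\asymp\frac1{\log^2(1/B)}.
\end{equation}
The scheme is designed for strong disorder. That \eqref{eq:conj} holds for every disorder was inferred from the perturbative instability of the pure chain \cite{DF}. It has been debated on numerical grounds \cite{HSW,LRSH}.
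\item The published exact and rigorous results of this kind that we know of concern models that reduce to free fermions and to products of random matrices \cite{MW,KV}. We refer to \cite{IM} for a review.
\end{itemize}

Our main results, Theorems~\ref{th:gap} and~\ref{th:mag}, show that under the two assumptions above
\begin{equation}\label{eq:key}
\bbP\big(\gamma_N>e^{-x}\big)\le2e^{-cN/x^2},\qquad m(B)\ge\frac c{\log^2(1/B)},
\end{equation}
for large $x$ and small $B$. This is the half of \eqref{eq:conj} which says that disorder is relevant, with the predicted exponents. It is universal: it covers, for instance, couplings taking the two values $1\pm10^{-6}$. We do \emph{not} prove the opposite bounds in \eqref{eq:conj}.

The proof follows the logic of the smoothing inequality, and of \cite{CCFS}. Tilting the law of the disorder by $\delta$ on $L$ sites has an entropic cost of order $\delta^2L$, so a tilt $\delta=L^{-1/2}$ is essentially free. We prove that the tilt multiplies a suitable susceptibility by at least $e^{c\delta L}$, \emph{whatever the environment}. This turns a susceptibility that is polynomial in the size and in the gap into one of order $e^{c\sqrt L}$, which forces a small gap. The linear gain is the difficult point, since the pure critical exponents say nothing at these scales. It comes from the correlation inequality of Theorem~\ref{th:ratio}. No renormalization or integrability is used.

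\section{Main results}

\subsection{Gap and magnetization}

Let $\varphi:(0,1)\to(0,\infty)$ be the quantile function of $J_1$. As $J_1$ is not constant, we can fix $p\in(0,\frac12)$ and $\theta>0$ such that
\begin{equation}\label{eq:theta}
\varphi(1-p)\ge e^\theta\varphi(p).
\end{equation}
The number $p\theta^2$ plays the role of the variance of $\log J_1$. In the next two statements, $c_0>0$ is an absolute constant, while $x_0<\infty$ and $B_0>0$ depend on the law of $J_1$.

\begin{theorem}[Activated scaling of the gap]\label{th:gap}
For all even $N$ and all $x\ge x_0$,
\[
\bbP\big(\gamma_N>e^{-x}\big)\le2\exp\Big(-c_0\,p\theta^2\,\frac N{x^2}\Big).
\]
In particular, $\lim_{\epsilon\downarrow0}\liminf_{N\to\infty}\bbP(\gamma_N\le e^{-\epsilon\sqrt N})=1$.
\end{theorem}

The effect of disorder is also visible in the thermodynamics. The energy gained per site in a field $B>0$ is
\[
\mathrm F_N(B):=\frac1N\Big[\min\operatorname{spec}H_N-\min\operatorname{spec}\Big(H_N-B\sum_{i=1}^NZ_i\Big)\Big].
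\]
Let $m_N(B)$ be the mean of $\frac1N\sum_iZ_i$ in any ground state of $H_N-B\sum_iZ_i$.

\begin{theorem}[Logarithmic magnetization]\label{th:mag}
For every $B\in(0,B_0)$, almost surely,
\[
\liminf_{N\to\infty}m_N(B)\ \ge\ \liminf_{N\to\infty}\frac{\mathrm F_N(B)}B\ \ge\ \frac{c_0\,p\theta^2}{\log^2(1/B)}.
\]
\end{theorem}

Thus any amount of disorder makes the zero-field susceptibility infinite, and the magnetization is not H\"older continuous at $B=0$ with any exponent.

\subsection{A correlation inequality}\label{sec:ineq}

Let $\cU$ and $\cV$ be two finite commutative groups of real symmetric matrices of the same size, whose elements square to the identity. We call $(\cU,\cV)$ a \emph{ferromagnetic pair} if:
\begin{itemize}
\item any $U\in\cU$ and $V\in\cV$ either commute or anticommute (in the second case we write $U\sim V$);
\item $\Tr(UV)=0$ unless $U=V=1$.
\end{itemize}
In the basic example, $\cU$ is generated by the $Z_i$ and $\cV$ by the $X_i$. Given $\cA\subseteq\cU$ and $\cB\subseteq\cV$, we consider the Hamiltonian $-K$, where
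\begin{equation}\label{eq:K}
K=\sum_{U\in\cA}a_U\,U+\sum_{V\in\cB}b_V\,V,\qquad a_U,b_V>0.
\end{equation}
We assume that the largest eigenvalue $\kappa$ of $K$ is simple. We denote by $\Omega$ a corresponding real unit eigenvector, the \emph{ground state}, and set $\hat H:=\kappa-K$ and $\langle W\rangle:=(\Omega,W\Omega)$.

The quantum Griffiths inequalities \cite{Gi,Ga,BLU} state that $\langle W\rangle$, for $W\in\cU$, increases with each $a_U$ and decreases with each $b_V$. They give no information when both kinds of couplings increase. We show that only local ratios matter.

\begin{theorem}[Monotonicity in the ratios]\label{th:ratio}
Let the coefficients in \eqref{eq:K} depend smoothly on a real parameter, with $\kappa$ remaining simple. If $a_U/b_V$ is non-decreasing whenever $U\sim V$, then $\langle W\rangle$ is non-decreasing for every $W\in\cU$.
\end{theorem}

Call $W,W'$ \emph{odd} if some orthogonal matrix anticommutes with both and commutes with every element of $\cA\cup\cB$. Then $\langle W\rangle=\langle W'\rangle=0$, and we define the \emph{susceptibility}
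\begin{equation}\label{eq:chi}
\chi(W,W'):=2\int_0^\infty(W\Omega,e^{-t\hat H}W'\Omega)\,\dd t .
\end{equation}
It is symmetric in $W,W'$, and it equals the derivative at $\epsilon=0$ of $\langle W'\rangle$ in the ground state of $K+\epsilon W$. If $\gamma$ is the spectral gap and $\|W\|=\|W'\|=1$, then
\begin{equation}\label{eq:chigap}
\chi(W,W')\le2/\gamma .
\end{equation}

\begin{corollary}[Cut inequality]\label{cor:cut}
Let $W,W'\in\cU$ be odd, and set $\chi:=\chi(W,W')$. Then $\chi\ge0$ and $\partial\chi/\partial a_U\ge0$ for all $U\in\cA$.

Moreover, let $\cB=\cB_0\cup\cB_1$ be a partition such that $W$ commutes with all elements of $\cB_1$, and $W'$ with all elements of $\cB_0$. Let $\cS$ be the set of $U\in\cA$ that anticommute with some element of $\cB_0$ and with some element of $\cB_1$. Then
\begin{equation}\label{eq:cut}
\sum_{U\in\cS}a_U\frac{\partial\chi}{\partial a_U}\ \ge\ \chi .
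\end{equation}
\end{corollary}

In words, the susceptibility is \emph{superlinear} in the couplings across any cut separating $W$ from $W'$. This goes in the direction opposite to the Simon--Lieb inequality. It has no analogue for classical Ising models on general graphs, where a single bond transmits the sublinear amount $\tanh J$.

\subsection{Further results}\label{sec:further}

Corollary~\ref{cor:cut} has direct consequences for the quantum Ising model on a finite graph, given by
\begin{equation}\label{eq:ising}
K=\lambda\sum_{\text{edges }xy}J_{xy}Z_xZ_y+\sum_xh_xX_x,\qquad\lambda,J_{xy},h_x>0 .
\end{equation}
On $\Z^d$ with $J\equiv h\equiv1$, let $\langle\cdot\rangle_\lambda$ be the infinite volume ground state with free boundary conditions. Let $\lambda_c$ be the threshold for spontaneous magnetization.

\begin{theorem}[The bound $\nu\le1$]\label{th:nu}
On any finite connected graph, $\lambda^{-\operatorname{dist}(x,y)}\chi(Z_x,Z_y)$ is non-decreasing in $\lambda$. On $\Z^d$, for every $d\ge1$ and $\lambda<\lambda_c$,
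\[
\limsup_{|x|\to\infty}\frac1{|x|_1}\log\langle Z_0Z_x\rangle_\lambda\le-\log\frac{\lambda_c}\lambda .
\]
\end{theorem}

The last bound is an equality for $d=1$.

Next we consider disordered chains that are not free fermion systems. Let $(J_{xy})_{x,y\in\Z}$ be non-negative, deterministic and periodic, with $J_{xy}=0$ for $|x-y|>r$. This includes ladders and strips. Let $h_x=e^{\sigma\omega_x}$, where the $\omega_x$ are i.i.d.\ standard Gaussian and $\sigma>0$. Denote by $\langle\cdot\rangle_n^+$ the ground state on $\{-n,\dots,n\}$ with all outside spins frozen to $+1$. The critical point $\lambda_c$ is now the infimum of the $\lambda$ for which the decreasing limit of $\langle Z_0\rangle_n^+$ is not a.s.\ zero.

\begin{theorem}[Divergence of the dynamical exponent]\label{th:z}
If $0<\lambda<\lambda_c<\infty$, the gap $\gamma_N^{\mathrm{Is}}$ of this model on $\{1,\dots,N\}$ satisfies, almost surely,
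\[
\liminf_{N\to\infty}\frac{\log(1/\gamma^{\mathrm{Is}}_N)}{\log N}\ \ge\ \frac{\sigma^2}{4r\log(\lambda_c/\lambda)} .
\]
\end{theorem}

For the nearest-neighbor chain, the free fermion value of this exponent is $\sigma^2/(2\log(\lambda_c/\lambda))$, cf.\ \cite{IM}.

\subsection{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:ratio} proves Theorem~\ref{th:ratio} and Corollary~\ref{cor:cut}.
\item Section~\ref{sec:ising} contains the applications to the Ising model.
\item Section~\ref{sec:gap} is devoted to Theorem~\ref{th:gap}, and Section~\ref{sec:mag} to Theorem~\ref{th:mag}.
\item Three lemmas, based on random geometry and on the Lee--Yang theorem, are proved in Appendices~\ref{app:loop} and~\ref{app:LY}.
\end{itemize}

\section{Proof of Theorem~\ref{th:ratio} and Corollary~\ref{cor:cut}}\label{sec:ratio}

We use Ginibre's positive cone \cite{Gi,Ga}, with the two copies of the system acting by left and right multiplication. This amounts to reflecting imaginary time, as in the inequalities of Messager and Miracle-Sol\'e \cite{MMS}. The new observation is that the \emph{energy current} $[\dot K,K]$ lies in the cone.

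\subsection{Proof of Theorem~\ref{th:ratio}}

Let $\cC$ be the closed convex cone generated by the products $UV$, with $U\in\cU$ and $V\in\cV$. Since $\Tr[(UV)^{\mathsf T}U'V']=\Tr[UU'\,V'V]\ge0$, we have
\begin{equation}\label{eq:pos}
\Tr(O^{\mathsf T}O')\ge0\qquad\forall\,O,O'\in\cC .
\end{equation}
For $O=U'V'$, the matrices $UO\pm OU$ equal $0$ or $2UU'V'$, and $OV\pm VO$ equal $0$ or $2U'V'V$. Hence
\begin{equation}\label{eq:stab}
UO\pm OU\in\cC,\qquad OV\pm VO\in\cC\qquad\forall\,O\in\cC,\ U\in\cU,\ V\in\cV .
\end{equation}
It follows that $O\mapsto KO+OK$ preserves $\cC$. Exponentiating, so does $O\mapsto e^{-t\hat H}Oe^{-t\hat H}$ for $t\ge0$. Taking $O=1$ and $t\to\infty$, we see that the projection $\rho$ on $\Omega$ belongs to $\cC$. By \eqref{eq:stab}, so does $[W,\rho]$.

Let a dot denote the derivative in the parameter. By the assumption on the ratios,
\[
S:=[\dot K,K]=2\sum_{U\sim V}\big(\dot a_Ub_V-a_U\dot b_V\big)\,UV\ \in\ \cC .
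\]
Differentiating $K\Omega=\kappa\Omega$ gives $\hat H\dot\Omega=(\dot K-\dot\kappa)\Omega$. Therefore $\hat H^2\dot\Omega=\hat H\dot K\Omega=S\Omega$, and since $\dot\Omega\perp\Omega$,
\[
\dot\Omega=\int_0^\infty t\,e^{-t\hat H}S\Omega\,\dd t .
\]
Using that $S$ is antisymmetric, we obtain
\[
2(W\Omega,\dot\Omega)=\int_0^\infty2t\,(W\Omega,e^{-t\hat H}S\Omega)\,\dd t=\int_0^\infty t\,\Tr\big([W,\rho]^{\mathsf T}\,e^{-t\hat H}Se^{-t\hat H}\big)\,\dd t .
\]
The left hand side is the derivative of $\langle W\rangle$. The right hand side is non-negative by \eqref{eq:pos}.\qed

\subsection{Proof of Corollary~\ref{cor:cut}}

We add a small source $\epsilon W$ or $\epsilon W'$ to $K$, and apply Theorem~\ref{th:ratio} to the other observable. Its mean is $\epsilon\chi+O(\epsilon^2)$, analytically in all the coefficients. Increasing $\epsilon$ alone gives $\chi\ge0$. Increasing $a_U$ alone gives $\partial\chi/\partial a_U\ge0$.

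Let $\cA_1$ be the set of $U\in\cA\setminus\cS$ that anticommute with some element of $\cB_1$. These commute with all of $\cB_0$. Define
\[
D_1:=\sum_{U\in\cA_1}a_U\frac\partial{\partial a_U}+\sum_{V\in\cB_1}b_V\frac\partial{\partial b_V},\qquad D_\cS:=\sum_{U\in\cS}a_U\frac\partial{\partial a_U}.
\]

First take the source $\epsilon W$, and multiply the coefficients of $\cA_1$, $\cB_1$ and $\cS$ by $e^s$. The ratios between $\cS$ and $\cB_0$ increase with $s$. All other ratios of anticommuting terms are constant, including those involving the source. Hence
\[
D_1\chi+D_\cS\chi\ge0 .
\]

Next take the source $\epsilon W'$, and multiply the coefficients of $\cA_1$ and $\cB_1$, \emph{as well as $\epsilon$}, by $e^{-s}$. The ratios between $\cS$ and $\cB_1$ increase, and all the others are constant. Hence
\[
-D_1\chi-\chi\ge0 .
\]
Both inequalities concern the same function, because $\chi$ is symmetric. Their sum is \eqref{eq:cut}.\qed

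\medskip

We record one more inequality for later use.

\begin{lemma}\label{lem:twist}
For $W,W'\in\cU$, $V\in\cV$ and $t\ge0$, we have $|(\Omega,W'Ve^{-t\hat H}W\Omega)|\le(\Omega,W'e^{-t\hat H}W\Omega)$.
\end{lemma}

\begin{proof}
Expand $\Tr(W'Ve^{tK}We^{sK})$ in a Dyson series in the terms $a_UU$, and move all elements of $\cU$ to the left. Apart from a positive coefficient, each integrand becomes $\pm\Tr(U^*VG)$, where $U^*\in\cU$ and $G$ is the exponential of a real linear combination of elements of $\cV$. Without $V$, the same integrand is $\Tr(U^*G)$. Both vanish unless $U^*=1$, in which case $|\Tr(VG)|\le\Tr G$. Sum the series, divide by $e^{(s+t)\kappa}$ and let $s\to\infty$.
\end{proof}

\section{Proof of Theorems~\ref{th:nu} and~\ref{th:z}}\label{sec:ising}

The ground state of \eqref{eq:ising} is unique by the Perron--Frobenius theorem, and the symmetry $\prod_xX_x$ makes the $Z_x$ odd. We use the Griffiths and GHS inequalities for the space-time representation of this model, for which we refer to \cite{BG}.

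\subsection{Proof of Theorem~\ref{th:nu}}

For $1\le n\le\operatorname{dist}(x,y)$, apply Corollary~\ref{cor:cut} with $W=Z_x$, $W'=Z_y$ and $\cB_0=\{X_z:\operatorname{dist}(x,z)<n\}$. The set $\cS$ consists of the edges between the spheres of radii $n-1$ and $n$ around $x$. These sets are disjoint, so
\[
\lambda\,\partial_\lambda\chi(Z_x,Z_y)\ge\operatorname{dist}(x,y)\,\chi(Z_x,Z_y),
\]
which is the first claim.

Now take a box in $\Z^d$ and $\lambda<\lambda'<\lambda_c$. Bj\"ornberg and Grimmett \cite{BG} proved that the total susceptibility of the infinite volume ground state is finite below $\lambda_c$. Thus $\chi(Z_0,Z_x)\le C(\lambda')$ at $\lambda'$, uniformly in $x$ and in the box. By the first claim, $\chi(Z_0,Z_x)\le C(\lambda')(\lambda/\lambda')^{|x|_1}$ at $\lambda$.

By the Griffiths inequalities, and comparison with an isolated spin,
\[
(Z_0\Omega,e^{-t\hat H}Z_x\Omega)\ge\langle Z_0Z_x\rangle\,(Z_x\Omega,e^{-t\hat H}Z_x\Omega)\ge\langle Z_0Z_x\rangle\,e^{-2t}.
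\]
Hence $\langle Z_0Z_x\rangle\le\chi(Z_0,Z_x)$. We conclude by letting the box grow, then $|x|\to\infty$, then $\lambda'\uparrow\lambda_c$.\qed

\subsection{Proof of Theorem~\ref{th:z}}

This is a rare stretch argument, as in \cite{GT}. Fix $\delta>\log(\lambda_c/\lambda)$. Let $\chi_n$ be the maximum of $\chi(Z_0,Z_y)$ over $n-r<|y|\le n$, for the model on $\{-n,\dots,n\}$ with free boundary conditions. By the GHS inequality, $\langle Z_0\rangle_n^+\le C\chi_n$. So at the coupling $\lambda e^\delta>\lambda_c$ there is $c>0$ such that $\bbP(\chi_n\ge c)\ge c$ for all $n$. By Theorem~\ref{th:nu}, at the coupling $\lambda e^{2\delta}$ the event
\[
\mathcal E_n:=\big\{\chi_n\ge c\,e^{\delta(n/r-1)}\big\}
\]
has probability at least $c$.

Dividing $K$ by $e^{2\delta}$ increases $\chi_n$. Hence $\mathcal E_n$ also has probability at least $c$ at the coupling $\lambda$, under the law $\tilde\bbP$ in which $\omega_{-n},\dots,\omega_n$ have mean $-2\delta/\sigma$. Under $\tilde\bbP$, the variable $\log(\dd\tilde\bbP/\dd\bbP)$ has mean $(2n+1)2\delta^2/\sigma^2$ and variance $O(n)$. Therefore, at the coupling $\lambda$,
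\[
\bbP(\mathcal E_n)\ge\exp\big(-4\delta^2n/\sigma^2-o(n)\big).
\]

Fix $\eta\in(0,1)$ and take $n=\lfloor(1-\eta)\sigma^2\log N/(4\delta^2)\rfloor$. The interval $\{1,\dots,N\}$ contains $N^{1-o(1)}$ disjoint translates of $\{-n,\dots,n\}$ by multiples of the period. The event $\mathcal E_n$ occurs in one of them, except with probability at most $\exp(-N^{\eta-o(1)})$, which is summable. Restoring the remaining edges increases the susceptibility, by Corollary~\ref{cor:cut}. By \eqref{eq:chigap}, almost surely $\gamma_N^{\mathrm{Is}}\le C'e^{-\delta n/r}$ for large $N$. It remains to let $\eta\downarrow0$ and $\delta\downarrow\log(\lambda_c/\lambda)$.\qed

\section{Proof of Theorem~\ref{th:gap}}\label{sec:gap}

\subsection{Notation}

A \emph{chain} is an interval $I\subset\Z$ with a positive even number of sites. The bond $i$ joins the sites $i$ and $i+1$. A bond of $I$ is \emph{even for $I$} if it splits $I$ into two parts of even size, and \emph{odd for $I$} otherwise.

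Conjugation by $\prod_{i\text{ even}}Y_i$ turns the Heisenberg Hamiltonian on $I$ into $-K_I$, where
\begin{equation}\label{eq:KI}
K_I:=\sum_{i,\,i+1\in I}J_i\,\big(X_iX_{i+1}+Z_iZ_{i+1}+X_iX_{i+1}Z_iZ_{i+1}\big).
\end{equation}
It turns $\sum_iZ_i$ into $-M$, where $M:=\sum_{i\in I}(-1)^iZ_i$. We work with $K_I$ from now on.

By the Lieb--Mattis theorem \cite{LM}, the ground state is unique and, before the conjugation, has total spin zero. We write $\gamma(I)$ for the gap and $\chi_I$ for the susceptibility \eqref{eq:chi}. We write $E_I(n)$ for the lowest energy in the sector $M=2n$, which is also the lowest energy in the sector $M=-2n$.

The following lemma, proved in Appendix~\ref{app:loop}, passes from short chains to long ones.

\begin{lemma}\label{lem:blocks}
Let $I$ be a chain.
\begin{enumerate}
\item We have $\gamma(I)=E_I(1)-E_I(0)$.
\item Let $I_1,\dots,I_m\subseteq I$ be disjoint chains, listed from left to right, such that $\min I_l-\min I\equiv l-1\pmod2$. Then
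\[
E_I(\lceil m/2\rceil)-E_I(0)\le\sum_{l=1}^m\gamma(I_l).
\]
\end{enumerate}
In particular, $\gamma(I)\le\gamma(I_1)$ for every chain $I_1\subseteq I$ such that $\min I_1-\min I$ is even.
\end{lemma}

\subsection{General strategy}

The proof rests on two deterministic statements. The first says that raising the even couplings amplifies whatever response is already present.

\begin{proposition}\label{pr:amp}
Let $o$ be an end site of a chain $I$, and let $j\in I$. Let $J'\ge J$ be couplings that coincide with $J$ on the bonds that are odd for $I$. The gap $\gamma'(I)$ for the couplings $J'$ and the susceptibility for the couplings $J$ satisfy
\[
\frac2{\gamma'(I)}\ \ge\ \chi_I(Z_o,Z_j)\prod_{\text{bonds $i$ between $o$ and $j$}}\frac{J_i'}{J_i}.
\]
\end{proposition}

The second provides a response to be amplified. It expresses the criticality of the model: two chains of opposite parities cannot both have a large gap and screen their ends.

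\begin{proposition}\label{pr:trans}
Let $L=2k\ge4$, and suppose that $J_1,J_k,J_{L-1}\le1$. Set
\[
I=\{1,\dots,L\},\qquad I'=\{2,\dots,L-1\},\qquad g=\min\{1,\gamma(I),\gamma(I')\}.
\]
There exist $\Lambda\in\{I,I'\}$, an end site $o$ of $\Lambda$ and $j\in\{k,k+1\}$ such that
\[
\chi_\Lambda(Z_o,Z_j)\ge c_1(g/L)^6,
\]
where $c_1>0$ is an absolute constant.
\end{proposition}

We prove them in \S\ref{sec:first} and \S\ref{sec:second}. In \S\ref{sec:coupling} we raise about $\sqrt L$ couplings at bounded entropic cost.

\subsection{First step: proof of Proposition~\ref{pr:amp}}\label{sec:first}

By translation and reflection we may take $I=\{1,\dots,L\}$ and $o=1$. Let $\cU$ be generated by $Z_1$ and by the matrices $X_iX_{i+1}$, $Z_iZ_{i+1}$ with $i$ even. Let $\cV$ be generated by $X_iX_{i+1}$, $Z_iZ_{i+1}$ with $i$ odd. Each group is commutative. A non-empty product of distinct generators is, up to a phase, a tensor product of Pauli matrices different from the identity, so it is traceless. Thus $(\cU,\cV)$ is a ferromagnetic pair. The operator \eqref{eq:KI} has the form \eqref{eq:K}, with the terms of even bonds in $\cA$ and those of odd bonds in $\cB$.

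Let $\ell$ be the largest odd integer not exceeding $j$, and set
\[
W:=Z_1,\qquad W':=Z_1Z_2\cdots Z_\ell .
\]
Both lie in $\cU$, and the symmetry $\prod_iX_i$ makes them odd. We have $Z_j=W'V$ with $V\in\cV$: take $V=Z_1\cdots Z_{\ell-1}$ if $j=\ell$, and $V=Z_1\cdots Z_{\ell+1}$ if $j=\ell+1$. Lemma~\ref{lem:twist} then gives
\[
\chi_I(Z_1,Z_j)\le\chi_I(W,W').
\]

The even bonds between $1$ and $j$ are the even $i<\ell$. For such an $i$, let $\cB_0$ and $\cB_1$ consist of the terms of the odd bonds to the left and to the right of $i$. Then $W$ commutes with $\cB_1$, $W'$ commutes with $\cB_0$, and $\cS$ consists of the three terms of the bond $i$. By Corollary~\ref{cor:cut}, $\chi_I(W,W')/J_i$ is non-decreasing in $J_i$. By the same corollary, $\chi_I(W,W')$ is non-decreasing in the other even couplings. We change $J$ into $J'$ one bond at a time, and apply \eqref{eq:chigap}.\qed

\subsection{Second step: proof of Proposition~\ref{pr:trans}}\label{sec:second}

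We connect $I$ to $I'$ through boundary fields. Along the way a unit of magnetization crosses the middle bond, in the manner of a Thouless pump \cite{T}.

For a chain $\Lambda$ with end sites $o,o'$, a \emph{boundary field} is an operator $\Phi=bZ_o+b'Z_{o'}$ with $b,b'\in[0,1]$. We denote by $\gamma_\epsilon$ the gap of $K_\Lambda+\epsilon\Phi$, and by $\langle\cdot\rangle_\epsilon$ the mean in its ground state. The next two lemmas are proved in Appendices~\ref{app:LY} and~\ref{app:loop}, respectively.

\begin{lemma}\label{lem:LY}
For all $\epsilon>0$, $0<g\le\gamma(\Lambda)$ and $j\in\Lambda$, the ground state of $K_\Lambda+\epsilon\Phi$ is unique, and
\[
\gamma_\epsilon\ge\min\Big\{\frac g2,\frac{g^2}{16\epsilon}\Big\},\qquad\langle Z_j\rangle_\epsilon\le\epsilon\,\chi_\Lambda(\Phi,Z_j).
\]
\end{lemma}

\begin{lemma}\label{lem:Q}
Let $k$ be a bond of $\Lambda$ with $J_k\le1$, and set $Q_\Lambda:=\sum_{i\in\Lambda,\,i\le k}(-1)^iZ_i$. If $|\langle Q_\Lambda\rangle_\epsilon|=\frac13$ for some $\epsilon>0$, then
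\[
\langle Z_k+Z_{k+1}\rangle_\epsilon\ge\frac{\gamma_\epsilon}{288\,|\Lambda|^2}.
\]
\end{lemma}

Set $R:=(192L/g)^2$ and consider the two families
\begin{equation}\label{eq:paths}
K_I+\epsilon(Z_1+Z_L),\quad0\le\epsilon\le R;\qquad K_{I'}+\epsilon(J_1Z_2+J_{L-1}Z_{L-1}),\quad0\le\epsilon\le1 .
\end{equation}
By Lemma~\ref{lem:LY}, all their gaps are at least $g^2/(16R)$. So in each family $\langle Q_\Lambda\rangle_\epsilon$ is continuous in $\epsilon$. It vanishes at $\epsilon=0$, by symmetry.

We claim that the two families end at nearly the same state. Write $K_I+R(Z_1+Z_L)=K_0+T$, where
\begin{align*}
K_0&:=K_{I'}+J_1Z_1Z_2+J_{L-1}Z_{L-1}Z_L+R(Z_1+Z_L),\\
T&:=J_1X_1X_2(1+Z_1Z_2)+J_{L-1}X_{L-1}X_L(1+Z_{L-1}Z_L).
\end{align*}
Let $\Pi$ be the projection on $\{Z_1=Z_L=1\}$. It commutes with $K_0$, and we have $\Pi T\Pi=0$ and $\|T\|\le4$.

On the range of $\Pi$, the operator $K_0-2R$ is the last operator of the second family, whose gap is at least $g^2/16$. Let $\kappa_0$ be the largest eigenvalue of $K_0$ on this range, with unit eigenvector $\psi_0$. Reversing an end spin lowers $K_0$ by at least $2R-2\ge R$, so $K_0\le\kappa_0-R$ on the range of $1-\Pi$.

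Let $\psi$ be the ground state of $K_0+T$, and set $y:=\|(1-\Pi)\psi\|$. Using $\psi_0$ as a trial state gives $(\psi,(K_0+T)\psi)\ge\kappa_0$. Therefore
\[
\max\Big\{Ry^2,\ \frac{g^2}{16}\big(1-(\psi,\psi_0)^2\big)\Big\}\le(\psi,(\kappa_0-K_0)\psi)\le(\psi,T\psi)\le8y .
\]
This yields first $y\le8/R$, and then
\[
1-(\psi,\psi_0)^2\le\frac{1024}{g^2R}=\frac1{(6L)^2}.
\]
Since $\|Q_I\|\le L$, the means of $Q_I$ in $\psi$ and in $\psi_0$ differ by at most $2L/(6L)=\frac13$.

On the range of $\Pi$ we have $Q_I=Q_{I'}-1$. It follows that
\[
|\langle Q_I\rangle_R|+|\langle Q_{I'}\rangle_1|\ge\tfrac23 .
\]
By continuity, in one of the families \eqref{eq:paths} there is an $\epsilon\in(0,R]$ with $|\langle Q_\Lambda\rangle_\epsilon|=\frac13$. For the corresponding chain $\Lambda$ and boundary field $\Phi$, Lemmas~\ref{lem:LY} and~\ref{lem:Q} give
\[
\chi_\Lambda(\Phi,Z_k+Z_{k+1})\ge\frac1R\cdot\frac{g^2}{16R}\cdot\frac1{288L^2}=4c_1\Big(\frac gL\Big)^6,
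\]
with an absolute constant $c_1>0$. The left hand side is a combination of four terms $\chi_\Lambda(Z_o,Z_j)$, with coefficients in $[0,1]$. One of them is at least $c_1(g/L)^6$.\qed

\subsection{The coupling}\label{sec:coupling}

We now bring in the disorder.

\begin{proposition}\label{pr:block}
For all large enough even $L$,
\[
\bbP\big(\gamma_L\le e^{-\theta\sqrt{pL}/60}\big)\ge\tfrac1{20}.
\]
\end{proposition}

\begin{proof}
Set $t_L:=(2L^6/c_1)^{1/7}e^{-\theta\sqrt{pL}/56}$. We assume that $\bbP(J_1\le1)\ge0.99$ and prove that $\bbP(\gamma_L\le t_L)\ge\frac1{20}$. This suffices, since the assumption can be arranged by multiplying all couplings by a constant, and $t_L=o(e^{-\theta\sqrt{pL}/60})$.

Write $J_i=\varphi(u_i)$, with $u_i$ i.i.d.\ uniform on $(0,1)$. Each bond with $u_i<p$ is declared \emph{raised} with probability $\delta:=(pL)^{-1/2}$, independently. Set $u_i':=1-u_i$ for raised bonds, and $u_i':=u_i$ for the others. By \eqref{eq:theta}, $\varphi(u'_i)\ge e^\theta J_i$ on raised bonds.

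Take $I,I',k$ as in Proposition~\ref{pr:trans}. For $\Lambda\in\{I,I'\}$, let $\gamma'(\Lambda)$ be the gap when $J_i$ is replaced by $\varphi(u_i')$ on the bonds that are even for $\Lambda$. For each of the eight triples $(\Lambda,o,j)$ in Proposition~\ref{pr:trans}, the number of raised bonds between $o$ and $j$ that are even for $\Lambda$ is binomial, with mean $(\frac14+o(1))\sqrt{pL}$. So for large $L$, with probability at least $0.9$, all eight numbers exceed $\frac18\sqrt{pL}$ and $J_1,J_k,J_{L-1}\le1$.

Let $g_*$ be the minimum of $1$ and the four gaps $\gamma(I),\gamma(I'),\gamma'(I),\gamma'(I')$. On the event just described, Propositions~\ref{pr:amp} and~\ref{pr:trans} give
\[
\frac2{g_*}\ge c_1\Big(\frac{g_*}L\Big)^6e^{\theta\sqrt{pL}/8},
\]
that is, $g_*\le t_L$. Since $t_L<1$, one of the four gaps is at most $t_L$.

Set $q:=\bbP(\gamma(I)\le t_L)$. Lemma~\ref{lem:blocks} gives $\gamma_L\le\gamma_{L-2}$, and $\gamma(I')$ has the law of $\gamma_{L-2}$. Hence $\bbP(\gamma(I')\le t_L)\le q$.

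The density of $u_i'$ is $1-\delta$ on $(0,p)$, $1+\delta$ on $(1-p,1)$, and $1$ elsewhere. Its square has integral $1+2p\delta^2=1+2/L$. At most $L/2$ bonds are modified in each chain, so by the Cauchy--Schwarz inequality the event $\{\gamma'(\Lambda)\le t_L\}$ has probability at most $\sqrt{(1+2/L)^{L/2}q}\le\sqrt{eq}$. Altogether
\[
2q+2\sqrt{eq}\ge0.9,
\]
which implies $q\ge\frac1{20}$.
\end{proof}

\subsection{Conclusion}

For $x$ large, let $L(x)$ be the smallest even integer $L$ such that $\theta\sqrt{pL}\ge60x$. By Proposition~\ref{pr:block},
\begin{equation}\label{eq:Lx}
L(x)\le\frac{4000\,x^2}{p\theta^2},\qquad\bbP\big(\gamma_{L(x)}\le e^{-x}\big)\ge\frac1{20}.
\end{equation}
The interval $\{1,\dots,N\}$ contains $\lfloor N/L(x)\rfloor$ disjoint chains of length $L(x)$ that start at odd sites. Their gaps are independent, and each is an upper bound for $\gamma_N$, by Lemma~\ref{lem:blocks}. Hence
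\[
\bbP(\gamma_N>e^{-x})\le(19/20)^{\lfloor N/L(x)\rfloor}\le2e^{-N/(20L(x))},
\]
which proves Theorem~\ref{th:gap}.\qed

\section{Proof of Theorem~\ref{th:mag}}\label{sec:mag}

In any state the mean of $H_N$ is at least $\min\operatorname{spec}H_N$. This gives $\mathrm F_N(B)\le B\,m_N(B)$, which is the first inequality.

Define $x$ by $e^{-x}=B/2$, set $L=L(x)$, and consider the chains
\[
I_l:=(l-1)(L+1)+\{1,\dots,L\},\qquad l\ge1 .
\]
Their first sites alternate in parity. Call the pair $(I_{2l-1},I_{2l})$ \emph{good} if both gaps are at most $B/2$. Let $n$ be the number of good pairs contained in $I=\{1,\dots,N\}$. By \eqref{eq:Lx} and the law of large numbers, almost surely
\[
\liminf_{N\to\infty}\frac nN\ge\frac1{800(L+1)} .
\]

Lemma~\ref{lem:blocks}, applied to the $2n$ chains of the good pairs, gives $E_I(n)-E_I(0)\le nB$. In the sector $\sum_iZ_i=2n$ of $H_N$, the field lowers the energy by $2nB$. Therefore $N\mathrm F_N(B)\ge nB$, and the bound on $L$ in \eqref{eq:Lx} completes the proof.\qed

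\appendix

\section{Loop representation}\label{app:loop}

We recall the representation of Aizenman and Nachtergaele \cite{AN}; see also \cite{ADW}. Up to an additive constant,
\begin{equation}\label{eq:TL}
K_\Lambda+\epsilon\Phi=\sum_i2J_i\,\mathsf E_i+2\epsilon b\,\mathsf P_o+2\epsilon b'\,\mathsf P_{o'},
\end{equation}
where $\mathsf E_i:=\frac12(1+X_iX_{i+1})(1+Z_iZ_{i+1})$ and $\mathsf P_j:=\frac12(1+Z_j)$. In the eigenbasis of the $Z_j$, the entries of $\mathsf E_i$ on the sites $i,i+1$ equal $1$ if the two spins agree both before and after, and $0$ otherwise.

The Poisson expansion of the exponential of \eqref{eq:TL} gives the following description of the thermal state at inverse temperature $\beta$. On $\Lambda\times(\R/\beta\Z)$, place \emph{bars} across each bond $i$ at rate $2J_i$, and \emph{marks} on the two end sites at rates $2\epsilon b$ and $2\epsilon b'$. \emph{Loops} are traced by following a time line up to a bar, crossing it, and continuing in the opposite time direction. Let $\P$ be this Poisson law, reweighted by a factor $2$ for each loop without marks. Give spin $+1$ to marked loops, and independent fair signs to the others. The resulting field $\mathsf s(j,t)$ has the imaginary time correlations of the $Z_j$. In particular, the thermal mean of $Z_j$ is the probability that $(j,0)$ lies on a marked loop.

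\subsection{Proof of Lemma~\ref{lem:Q}}

Given the bars and the marks, the mean of $\sum_{i\le k}(-1)^i\mathsf s(i,u)$ is the integer
\[
\mathsf q(u):=\sum_{i\le k}(-1)^i\,\mathbf 1\{(i,u)\text{ lies on a marked loop}\}.
\]
Fix $t>0$ and set $\bar{\mathsf q}:=\frac1t\int_0^t\mathsf q(u)\,\dd u$. As $\beta\to\infty$, the mean of $\bar{\mathsf q}$ tends to $\pm\frac13$. Conditional expectation reduces the variance, so
\[
\limsup_{\beta\to\infty}\operatorname{Var}\bar{\mathsf q}\le\frac1{t^2}\int_0^t\!\!\int_0^t|\Lambda|^2e^{-\gamma_\epsilon|u-v|}\,\dd u\,\dd v\le\frac{2|\Lambda|^2}{t\gamma_\epsilon}.
\]
By Chebyshev's inequality, $\limsup_\beta\P(\bar{\mathsf q}\in\Z)\le18|\Lambda|^2/(t\gamma_\epsilon)$.

The two sites of a bar lie on a common loop just before it, and on a common loop just after it. If the bar is on a bond $i\ne k$, their contributions to $\mathsf q$ are absent or cancel. So $\bar{\mathsf q}\notin\Z$ requires a bar on the bond $k$, during $[0,t]$, that is touched by a marked loop. If such a bar is removed, one of its two endpoints still lies on a marked loop. Putting it back multiplies the weight by at most $2$. By the Mecke formula, the expected number of such bars is at most $4J_kt$ times the thermal mean of $Z_k+Z_{k+1}$.

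Letting $\beta\to\infty$, we get
\[
1\le\frac{18|\Lambda|^2}{t\gamma_\epsilon}+4t\,\langle Z_k+Z_{k+1}\rangle_\epsilon .
\]
The choice $t=36|\Lambda|^2/\gamma_\epsilon$ gives the claim.\qed

\subsection{Proof of Lemma~\ref{lem:blocks}}

\emph{Part (1).} The inequality $\gamma(I)\le E_I(1)-E_I(0)$ is clear. For the converse, take $I=\{1,\dots,L\}$ and restrict to the sector $M=0$. By $SU(2)$ symmetry, this sector meets every eigenspace.

We label its basis vectors by the heights $\eta_j:=\sum_{i\le j}(-1)^iZ_i$. These are the $\pm1$ paths from $0$ to $0$, which form a distributive lattice. Up to a constant,
\[
K_I=-\sum_j\tfrac12J_j(\eta_{j+1}-\eta_{j-1})^2+\sum_j2J_j\,\mathsf F_j,
\]
where $\mathsf F_j$ flips a corner of the path at $j$, and vanishes if there is none. The Trotter approximation with step $\delta$ gives a measure on periodic sequences of paths. Its weight is a product of factors
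\[
e^{-\delta J_j(\eta_{j+1}-\eta_{j-1})^2/2}\qquad\text{and}\qquad(2\delta J_j)^{|\eta_j-\eta'_j|/2}\prod_{i\ne j}\mathbf 1\{\eta_i=\eta_i'\},
\]
where $\eta,\eta'$ are consecutive paths. For small $\delta$, each factor satisfies the FKG lattice condition. Letting $\delta\to0$ and $\beta\to\infty$, we find that the symmetric bilinear form
\[
C_t(f,f'):=(f\Omega,e^{-t\hat H}f'\Omega)-\langle f\rangle\langle f'\rangle
\]
is non-negative on increasing functions of $\eta$.

Let $A:=\sum_j\eta_j$. For any $f$, both $aA+f$ and $aA-f$ are increasing when $a$ is large. Hence $C_t(f,f)\le a^2C_t(A,A)$. By Perron--Frobenius, $\Omega$ has positive components in this sector. So we may choose $f=\psi/\Omega$, where $\psi$ is a real normalized first excited state, and then $C_t(f,f)=e^{-t\gamma(I)}$. On the other hand, $A\Omega$ is a linear combination of the vectors $Z_j\Omega$, which have total spin $1$ before the conjugation. Thus $C_t(A,A)\le\|A\|^2e^{-t(E_I(1)-E_I(0))}$. We conclude by letting $t\to\infty$.

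\smallskip

\emph{Part (2).} We use the loop measure $\P_I$ without marks. Let $\mathsf w\le|I|$ be the number of loops that wind around the time circle. A loop runs upwards on sites of one parity, and downwards on the others. So its contribution to $M$ is $0$ if it is contractible, and a fair sign if it winds. In particular $\mathsf w$ is even, and
\[
2^{-|I|}\,\P_I(\mathsf w\ge2n)\le\P_I(M=2n)\le\P_I(\mathsf w\ge2n).
\]
Consequently
\begin{equation}\label{eq:rate}
\lim_{\beta\to\infty}-\frac1\beta\log\P_I(\mathsf w\ge2n)=E_I(n)-E_I(0).
\end{equation}

Color the strip between the time lines $i$ and $i+1$ black if the bond $i$ is odd for $I$, and white otherwise. Close the cylinder into a sphere with two white caps. A bar \emph{cuts} its own strip and \emph{joins} the two neighboring regions of the other color. The loops are then the boundaries between black and white.

Fix one color. By Euler's formula, the number of loops equals, up to a constant, twice the number of components of this color, plus the number of joining bars, minus the number of cutting bars. So a new joining bar multiplies the weight by $2$ if its ends were already connected, and by $\frac12$ otherwise. A new cutting bar multiplies it by $2$ if it disconnects a component, and by $\frac12$ otherwise. For either color, $\P_I$ is thus a random-cluster measure with cluster weight $4$.

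Give $I_l$ the color of its first strip. These colors alternate, starting with black. Let $\mathcal W_l$ be the event that the strips and bars of $I_l$ contain a path of this color that winds around the time circle. This event is increasing in the joining bars and decreasing in the cutting bars. For the isolated chain $I_l$, it is the event $\{\mathsf w\ge2\}$.

The configuration outside $I_l$ can only add connections between the strips of this color inside $I_l$. So the usual comparison of boundary conditions applies (Holley's criterion, after discretizing time). It shows that, given the bars on all other bonds, $\mathcal W_l$ has probability at least $\P_{I_l}(\mathsf w\ge2)$.

Two winding paths of different colors are separated by a winding loop. Since both caps are white, on $\bigcap_l\mathcal W_l$ we have $\mathsf w\ge2\lceil m/2\rceil$. Therefore
\[
\P_I\big(\mathsf w\ge2\lceil m/2\rceil\big)\ge\prod_{l=1}^m\P_{I_l}(\mathsf w\ge2).
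\]
The claim follows from \eqref{eq:rate} and Part (1).\qed

\section{Lee--Yang estimates}\label{app:LY}

\subsection{Absence of zeros}

Set $K_z:=K_\Lambda+z\Phi$. We need the following form of the quantum Lee--Yang theorem of Asano \cite{A} and of Suzuki and Fisher \cite{SF}. For $\beta>0$ and $j\in\Lambda$,
\begin{equation}\label{eq:LY}
\Tr\big[\big(\mathsf P_j+\zeta(1-\mathsf P_j)\big)e^{\beta K_z}\big]\ne0\qquad\text{if }\operatorname{Re}z>0,\text{ and }|\zeta|<1\text{ or }\zeta=1 .
\end{equation}

We recall the argument. Up to a positive constant, $e^{\beta K_z}$ is the limit as $n\to\infty$ of $(e^{\beta z\Phi/n}\prod_i(1+\delta_i\mathsf E_i))^n$, where $\delta_i=2\beta J_i/n$. The corresponding trace is a sum over spins placed on the wires that connect the factors $1+\delta_i\mathsf E_i$.

Attach a variable to each of the four legs of such a factor, recording a spin $-1$. The generating polynomial of the factor is
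\[
(1+u_1v_1)(1+u_2v_2)+\delta_i(1+u_1u_2)(1+v_1v_2).
\]
A zero in the open unit polydisc would mean that $\mu(u_1)/\mu(v_2)=-\delta_i$, where $\mu(w):=(1+wv_1)/(1+wu_2)$. This is impossible, because $\mu$ maps the unit disc onto a convex set that avoids $0$.

Asano's contraction lemma states that if $a+bu+cv+duv$ has no zero with $|u|,|v|<1$, then $a+dw$ has no zero with $|w|<1$. We apply it to the two ends of each wire. It shows that the trace is non-zero whenever every wire gives the spin $-1$ a relative weight of modulus less than $1$.

In our trace these weights have modulus at most $1$. Multiply them all by $r<1$, and let $r\uparrow1$, then $n\to\infty$, and finally $\zeta\to1$. Each limit is positive for $z,\zeta>0$, so Hurwitz's theorem gives \eqref{eq:LY}.

\subsection{Proof of Lemma~\ref{lem:LY}}

For the gap we adapt the subharmonicity argument of Penrose and Lebowitz \cite{PL}. Gap bounds from the Lee--Yang property, for a field acting on all sites, were recently obtained in \cite{BGLW,RT}.

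Let $\kappa_1(z)\ge\kappa_2(z)$ be the two largest real parts of eigenvalues of $K_z$, counted with multiplicity. They are continuous in $z$. By \eqref{eq:LY}, the functions $f_\beta(z):=(\Tr e^{\beta K_z})^{1/\beta}$ are holomorphic and zero-free on $\{\operatorname{Re}z>0\}$. For $\beta\ge1$ they are locally uniformly bounded, and they converge on the positive axis as $\beta\to\infty$. By the theorems of Vitali and Hurwitz, they converge to a zero-free holomorphic function $f$.

For fixed $z$, the quantity $e^{-\beta\kappa_1}\Tr e^{\beta K_z}$ is a non-zero trigonometric polynomial in $\beta$, plus a term tending to zero. Thus $\limsup_\beta|f_\beta|=e^{\kappa_1}$, and $\kappa_1=\log|f|$ is harmonic. Next, $\kappa_1+\kappa_2$ is the logarithm of the spectral radius of the second exterior power of $e^{K_z}$. It is subharmonic by Vesentini's theorem \cite[Theorem~6.4.2]{R}. Hence $\kappa_1-\kappa_2$ is non-negative and superharmonic on the right half-plane.

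For $|z|\le g/8$ we have $\|z\Phi\|\le g/4$. Since $K_\Lambda$ is self-adjoint with gap at least $g$, it follows that $\kappa_1-\kappa_2\ge g/2$ there. On the region $\{\operatorname{Re}z>0,\ |z|>g/8\}$, consider the harmonic function $\frac{g^2}{16}\operatorname{Re}\frac1z$. It is at most $g/2$ on the half-circle, and it vanishes on the imaginary axis and at infinity. By the minimum principle, it is a lower bound for $\kappa_1-\kappa_2$. Taking $z=\epsilon$ proves uniqueness of the ground state and the first inequality.

For the second inequality, set $T_+:=\Tr[\mathsf P_je^{\beta K_z}]$ and $T_-:=\Tr[(1-\mathsf P_j)e^{\beta K_z}]$. By \eqref{eq:LY}, $|T_-|\le|T_+|$ and $T_++T_-\ne0$. So the thermal mean of $Z_j$, namely $(T_+-T_-)/(T_++T_-)$, is holomorphic with non-negative real part on the right half-plane. Harnack's inequality, followed by the limit $\beta\to\infty$, gives
\[
\langle Z_j\rangle_\epsilon\le\frac\epsilon{\epsilon'}\,\langle Z_j\rangle_{\epsilon'}\qquad\text{for }0<\epsilon'<\epsilon .
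\]
As $\epsilon'\downarrow0$, the right hand side tends to $\epsilon\,\chi_\Lambda(\Phi,Z_j)$.\qed

\end{document}
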